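\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\pa}{\partial}
\renewcommand{\th}{\theta}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\begin{document}

\title[Boltzmann shock profiles of arbitrary strength]{Shock Profiles of Arbitrary Strength for the Boltzmann Equation with or without Angular Cutoff}
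\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every shock of the compressible Euler system for a monatomic gas, whatever its Mach number, has a Boltzmann shock profile. The result holds for hard spheres and for non-cutoff kernels with $-2<\ga\le2$ and any angular singularity $s\in(0,1)$. The profile is a non-negative weak solution, without renormalization or defect measure. It has moments of all orders and converges to the two Rankine--Hugoniot Maxwellians. The main ingredients are an inflow problem in a long slab whose boundary data are selected by the entropy flux, a bound on the density coming from the entropy dissipation, and an anisotropic Povzner inequality.
\end{abstract}
\subjclass[2020]{Primary 35Q20; Secondary 76P05, 76L05, 82C40}
\keywords{Boltzmann equation, shock profile, large amplitude, non-cutoff, inflow boundary}
\maketitle
\tableofcontents

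\section{Introduction}
In 1982, R. E. Caflisch and B. Nicolaenko \cite{CN} showed that a sufficiently weak shock of the Euler system is resolved by a travelling wave of the cutoff Boltzmann equation. Positivity, velocity localization and long-range interactions were treated later; see Section \ref{SecRelated}. These constructions all bifurcate from a sonic Maxwellian, so the Mach number must be close to one. A strong shock is only a few mean free paths thick, and it is a standard example of a flow that requires a kinetic description. To our knowledge, the existence of its profile has remained open, even for hard spheres.

\smallskip
D. Deng \cite{Deng} solved the non-cutoff equation near a Maxwellian in bounded domains, with inflow or Maxwell boundary conditions, and listed wave solutions among the next problems for long-range interactions. In this paper we construct shock profiles of every strength, for all the kernels considered in \cite{Deng} and for hard spheres. The construction goes through an inflow problem, which now has to be solved far from equilibrium.

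\subsection{Model and shock data}
After a Galilean transformation, and a reflection if necessary, a planar shock is at rest and the gas crosses it normally from left to right. Its profile $F(x,v)\ge0$, with $x\in\R$ and $v\in\R^3$, should solve
\begin{align}\label{B}
v_1\pa_xF=Q(F),\qquad F(-\infty,\cdot)=M_-,\qquad F(+\infty,\cdot)=M_+ .
\end{align}
The collision operator is
\begin{align*}
Q(f)=\int_{\R^3}\int_{\S^2}B\,(f'f'_*-ff_*)\,d\si dv_*,\qquad
v',\,v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\si .
\end{align*}
We write $w=v-v_*$, and let $\th$ be the angle between $w$ and $\si$. By the usual symmetrization, $B$ is supported in $\th\le\pi/2$. We assume that $B=|w|^\ga b(\th)$, where $b$ is bounded on $[\th_0,\pi/2]$ for each $\th_0>0$ and
\begin{align}\label{kernel}
-2<\ga\le2,\qquad b\ge b_0>0\ \text{ on }(0,\pi/2],\qquad \int_{\S^2}b\,\th^2\,d\si<\infty .
\end{align}
This includes hard spheres ($\ga=1$, $b$ constant) and the non-cutoff kernels $b\approx\th^{-2-2s}$, $0<s<1$. In particular it includes the repulsive potentials $r^{-q}$ with $q>4/3$.

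\smallskip
The end states are Maxwellians
\begin{align*}
M_\pm=\rho_\pm(2\pi T_\pm)^{-3/2}\exp\Big(-\frac{|v-u_\pm e_1|^2}{2T_\pm}\Big).
\end{align*}
The upstream state is any supersonic one:
\begin{align}\label{super}
\rho_->0,\qquad T_->0,\qquad u_->\sqrt{5T_-/3}.
\end{align}
Put $\psi=(1,v_1,|v|^2)$ and
\begin{align*}
\J=(J_0,J_1,J_2)=\int_{\R^3}v_1\psi M_-\,dv .
\end{align*}
The downstream state $M_+$ is the only other Maxwellian of this form with flux $\J$, and the entropy jump
\begin{align*}
\Delta=J_0\Big(\log\frac{T_+^{3/2}}{\rho_+}-\log\frac{T_-^{3/2}}{\rho_-}\Big)
\end{align*}
is positive. These classical facts are recalled in Lemma \ref{LemRH}.

\subsection{Notations and weak formulation}
Let $\<v\>=(1+|v|^2)^{1/2}$, $v=(v_1,v_\perp)$ and $B_R=\{|v|\le R\}$. For a function of $v$ we set
\begin{align*}
\rho(f)=\int f\,dv,\qquad m_k(f)=\int|v|^kf\,dv,\qquad \|f\|_k=\int\<v\>^k|f|\,dv ,
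\end{align*}
and $L^1_k$ is the space with norm $\|\cdot\|_k$. A function is \emph{axisymmetric} if it depends on $v$ only through $(v_1,|v_\perp|)$. Positive constants $c,C$ may depend on $B$ and $M_-$. They depend on the approximation index $n$ only when this is indicated.

The entropy dissipation is
\begin{align*}
D(f)=\frac14\iiint B\,E\,d\si dv_*dv,\qquad E=(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}.
\end{align*}
The operator $Q$ acts on a test function $\phi$ by
\begin{align}\label{weakQ}
\int Q(f)\phi\,dv=\frac12\iint|w|^\ga\,\K_b\phi\,ff_*\,dv_*dv,\qquad
\K_b\phi=\int_{\S^2}b\,(\phi'+\phi'_*-\phi-\phi_*)\,d\si ,
\end{align}
where the azimuthal integration around $w$ is performed first.

\subsection{Main result}
\begin{Thm}[Shock profiles of arbitrary strength]\label{Main}
Let $B$ satisfy \eqref{kernel} and let $M_-$ satisfy \eqref{super}. There is an axisymmetric function $F\ge0$ on $\R\times\R^3$ with the following properties.
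\begin{enumerate}
\item For every $k\ge0$,
\begin{align*}
\sup_{y\in\R}\int_y^{y+1}\big(\|F\|_k+\rho(F)m_4(F)\big)\,dx<\infty .
\end{align*}
Moreover, $\int v_1\psi F\,dv=\J$ for a.e.\ $x$, and $\int_\R D(F)\,dx\le\Delta$.
\item Let $\varphi\in C^2_c(\R\times\R^3)$, and if $\ga<0$ assume that $\varphi$ vanishes near $\{v=0\}$. Then
\begin{align}\label{weak}
-\iint v_1F\,\pa_x\varphi\,dvdx=\frac12\iiint|w|^\ga\,\K_b\varphi\,FF_*\,dv_*dvdx ,
\end{align}
and both integrals converge absolutely.
\item For every $k\ge0$,
\begin{align}\label{ends}
\lim_{y\to\pm\infty}\int_y^{y+1}\|F(x)-M_\pm\|_k\,dx=0 .
\end{align}
\item Suppose that $b$ is integrable and $\ga\ge0$, as for hard spheres. Then for a.e.\ $v$ the function $F(\cdot,v)$ is locally absolutely continuous and satisfies $v_1\pa_xF=Q(F)$ almost everywhere, and
\begin{align*}
\lim_{x\to\pm\infty}\int v_1^2\,|F(x,v)-M_\pm(v)|\,dv=0 .
\end{align*}
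\end{enumerate}
\end{Thm}

By \eqref{ends}, the functions $F(x/\ve,v)$, which solve the steady equation with Knudsen number $\ve$, converge in $L^1_{loc}(\R;L^1_k)$ to $M_-\1_{x<0}+M_+\1_{x>0}$ as $\ve\to0$. Thus every Euler shock is a hydrodynamic limit of exact solutions of the Boltzmann equation.

\subsection{Main difficulties and idea of the proof}
\subsubsection{Excluding constant solutions}
Both $M_-$ and $M_+$ solve the equation, and a profile can escape to infinity by translation. We solve a regularized problem in the slab $[-n,n]$, with inflow $M_-e^{\al\cdot\psi}$ on the left and $\tau M_-$ on the right. The four parameters $(\al,\tau)$ are unknowns. They have to make the flux equal to that of $M_-$, and the relative entropy flux at $x=0$ equal to a fixed number $-\eta\in(-\Delta,0)$. The form $\xi\mapsto\int v_1(\xi\cdot\psi)^2M_-\,dv$ is positive definite because $M_-$ is supersonic. This fact and the $H$-theorem give the signs needed for a single application of Schauder's theorem. Only the left inflow is close to $M_-$; nothing is assumed small in the solution.

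\subsubsection{The density}
The only pointwise upper bound given by the conservation laws is on $\int v_1^2F\,dv$, and it says nothing about particles with $v_1\approx0$. However, most collisions produce velocities with $|v_1|\gtrsim|w|$. The entropy dissipation therefore controls the product $\rho\,m_4$ on bounded sets of velocities. Since the energy flux is not zero, $m_4$ is bounded below, and a bound on $\rho$ follows.

\subsubsection{Fast particles}
To identify the end states we must show that no energy flux escapes to infinite velocities. The usual Povzner inequality needs an upper bound on the temperature, which we do not have: much of the mass could move very fast along the plane $v_1=0$. We multiply the radial weight by an angular factor that peaks on this plane, so that collisions between two such particles become dissipative. When $\int b\,\th\,d\si<\infty$, this factor is the equilibrium potential of a thin equatorial band for a jump process on $\S^2$.

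\subsection{Related works}\label{SecRelated}
\subsubsection{Shock profiles}
Weak shocks for cutoff kernels were constructed in \cite{NT,CN}. Liu--Yu \cite{LY1,LY2} proved their positivity and developed the invariant manifolds of the steady equation, and M\'etivier--Zumbrun \cite{MZ} obtained sharp velocity localization. Pogan--Zumbrun \cite{PZ} studied the decay of profiles of any amplitude, assuming that they exist. For long-range interactions, weak shocks were obtained by Albritton--Bedrossian--Novack \cite{ABN} for the Landau equation and by Wynter \cite{Wy} for the non-cutoff Boltzmann equation. Profiles of arbitrary strength are known for the Navier--Stokes system \cite{Gi} and for some kinetic models, such as the scalar Perthame--Tadmor model \cite{Go}. For the Boltzmann equation they have been studied by formal approximations since Mott-Smith \cite{MS}.

\subsubsection{Boundary value problems}
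For long-range interactions in domains, we refer to \cite{Deng,CM} and to the recent work \cite{KS} on steady states; these results are close to equilibrium. Large steady solutions in a finite slab were constructed for cutoff kernels by Arkeryd--Nouri \cite{AN1,AN2}. We borrow from them two ideas: the use of the entropy dissipation in place of the entropy, and the rescaling of the space variable by a functional of the solution. The signature of the flux form is central in the linear theory of boundary layers \cite{CGS}, and relative entropy fluxes were used for evaporation and condensation in \cite{BGH}. Topological constructions of shock layers for gradient-like systems go back to Conley--Smoller \cite{CS}. We also use Carleman's integrals over planes \cite{Ca}, Povzner's method \cite{Po}, the comparison of gain and loss terms of DiPerna--Lions \cite{DL}, and the compactness of the gain term \cite{Li,BD}.

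\subsection{Discussions}
Theorem \ref{Main} is an existence theorem for weak solutions. We do not prove uniqueness up to translation, smoothness, stability, or a rate in \eqref{ends}. Potentials with $\ga\le-2$ and the Landau equation are not covered.

\subsection{Outline of the paper}
Section \ref{SecTool} collects estimates in the velocity variable. Section \ref{SecPov} proves the Povzner inequality. In Section \ref{SecSlab} we solve the inflow problem, and in Section \ref{SecUnif} we derive bounds independent of the slab. Theorem \ref{Main} is proved in Section \ref{SecLimit}.

\section{Toolbox}\label{SecTool}
\subsection{The two Maxwellians}
\begin{Lem}\label{LemRH}
Assume \eqref{super}.
\begin{enumerate}
\item There are exactly two axisymmetric Maxwellians $M_\pm$ with flux $\J$, and $J_0J_2>J_1^2$.
\item $\int v_1\big(M_+\log(M_+/M_-)-M_++M_-\big)\,dv=-\Delta<0$.
\item $\int v_1(\xi\cdot\psi)^2M_-\,dv>0$ for every $\xi\in\R^3\setminus\{0\}$.
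\end{enumerate}
\end{Lem}
\begin{proof}
The flux of the Maxwellian with parameters $(\rho,ue_1,T)$ is
\begin{align*}
\big(\rho u,\ \rho u^2+\rho T,\ \rho u(u^2+5T)\big).
\end{align*}
Hence $J_0J_2-J_1^2=\rho_-^2T_-(3u_-^2-T_-)>0$. With $P=J_1/J_0$, the flux equals $\J$ if and only if
\begin{align*}
\rho=J_0/u,\qquad T=u(P-u),\qquad 4u^2-5Pu+J_2/J_0=0 .
\end{align*}
By \eqref{super}, $\frac58P<u_-<P$. So the roots are $u_\mp=\frac58P(1\pm y)$ with $0<y<\frac35$, and both give positive $\rho$ and $T$. This proves (1).

The function $\log M_-$ is a combination of the components of $\psi$. The integral in (2) therefore equals $\int v_1(M_+\log M_+-M_-\log M_-)\,dv=-\Delta$. The formulas above give $\Delta/J_0=3\operatorname{artanh}(5y/3)-5\operatorname{artanh}y$, which is positive by strict convexity.

For (3), put $z=(v-u_-e_1)/\sqrt{T_-}$ and write $\xi\cdot\psi=\zeta_0+\zeta_1z_1+\zeta_2(|z|^2-3)/\sqrt6$. The integral equals
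\begin{align*}
\rho_-\Big(u_-|\zeta|^2+2\sqrt{T_-}\,\zeta_1\big(\zeta_0+\sqrt{2/3}\,\zeta_2\big)\Big)\ge\rho_-\big(u_--\sqrt{5T_-/3}\big)|\zeta|^2 .\qedhere
\end{align*}
\end{proof}

\subsection{Approximate kernels}
For $n\ge1$ we define
\begin{align*}
B_n=\Phi_n(|w|)\,b_n(\th),\qquad \Phi_n(r)=\min\{r^\ga,n,nr^4\},\qquad b_n=\min\{b,n\th\}.
\end{align*}
We also use the reference kernel $B_*=b_*\th\,\Phi_*(|w|)$, where $\Phi_*(r)=\min\{r^4,r^{-2}\}$ and $b_*=\min\{1,b_0/2\}$. Then $B_*\le B_n\uparrow B$. The collision operator, gain term, collision frequency and dissipation associated with $B_n$ are written $Q_n$, $Q_n^+$, $\nu_n$, $D_n$, and similarly for $B_*$. Thus $Q_n(f)=Q_n^+(f)-\nu_n(f)f$ and $D_*\le D_n\le D$.

For any angular kernel $\tilde b\ge0$ and any $\phi\in C^2$,
\begin{align}\label{Kbound}
|\K_{\tilde b}\phi(v,v_*)|\le C|w|^2\Big(\int\tilde b\,\th^2d\si\Big)\sup_{|z|^2\le|v|^2+|v_*|^2}|\nabla^2\phi(z)| .
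\end{align}
To see this, let $V=(v+v_*)/2$ and $g(z)=\phi(V+z)+\phi(V-z)$, so that $\nabla g(0)=0$. Expand $g$ to second order between $z=w/2$ and $z'=|w|\si/2$. We have $|z'-z|\le\th|z|$, and the azimuthal mean of $z'-z$ is $(\cos\th-1)z$. This gives \eqref{Kbound}. By dominated convergence, $\K_b\phi$ is continuous in $(v,v_*)$. Since $\int(b-b_n)\th^2d\si\to0$ and $\ga>-2$, we also get
\begin{align}\label{Kconv}
\Phi_n(|w|)\K_{b_n}\phi\to|w|^\ga\K_b\phi\quad\text{locally uniformly on }\R^6 .
\end{align}

\subsection{The gain term}
For $f\ge0$, let $\N(f)$ be the supremum of $\de^{-1}\int_Sf\,dv$ over all $\de>0$ and all regions $S$ between two parallel planes at distance $\de$. We recall that the subset of $\S^2$ between two parallel planes at distance $\de$ has measure at most $2\pi\de$.

\begin{Lem}\label{LemGain}
Let $Q^+$ be the gain term of a kernel $\tilde B=\tilde\Phi(|w|)\tilde b(\th)$ with bounded factors, and suppose that $\tilde B\le A\th\min\{1,|w|^2\}$.
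\begin{enumerate}
\item For $f\ge0$, we have $\N(Q^+(f))\le CA\rho(f)^2$ and $\|Q^+(f)\|_{L^\infty}\le CA\rho(f)\N(f)$.
\item If $0\le f_i\rightharpoonup f$ weakly in $L^1$, then $Q^+(f_i)\to Q^+(f)$ strongly in $L^1$.
\end{enumerate}
\end{Lem}
The lemma applies to $B_n$ with $A=n^2$, and to $B_*$ with $A=1$.
\begin{proof}
We have $\int Q^+(f)\phi\,dv=\iint ff_*\int\tilde B\phi(v')\,d\si\,dv_*dv$. If $S$ has width $\de$, the set $\{\si:v'\in S\}$ has measure at most $4\pi\de/|w|$. This gives the first bound. For the second, fix $v$ and let $\Pi_{v,v'}$ be the plane through $v'$ orthogonal to $v'-v$. Carleman's change of variables reads
\begin{align*}
\iint f_*\tilde B\phi(v')\,d\si dv_*=\int\phi(v')\int_{\Pi_{v,v'}}\frac{4\tilde B}{|v'-v||w|}f_*\,d\Pi(v_*)\,dv' .
\end{align*}
The quotient is at most $CA$, because $|v'-v|=|w|\sin\frac\th2$. The integral of $f$ over $\Pi_{v,v'}$ is at most $\N(f)$ for a.e.\ $v'$. This proves (1).

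For (2), weak convergence follows from that of $f_i\otimes f_i$. We use the following theorem of Bouchut--Desvillettes \cite{BD}, a form of Lions' result \cite{Li}: for a product kernel with bounded factors, $\|Q^+(g)\|_{\dot H^1(\R^3)}\le C\|\<v\>g\|_{L^2}^2$. By Rellich's theorem, $Q^+(\min\{f_i,R\}\1_{B_R})$ is relatively compact in $L^1$ for each $R$. By the Dunford--Pettis theorem, these truncations approximate $f_i$ in $L^1$ uniformly in $i$ as $R\to\infty$. Since $\tilde B$ is bounded, $Q^+(f_i)$ is relatively compact.
\end{proof}

\subsection{Estimates by the entropy dissipation}
We use the elementary inequality
\begin{align}\label{DL}
ff_*\le Kf'f'_*+\frac{E}{\log K},\qquad K\ge2 .
\end{align}

\begin{Lem}\label{LemDiss}
Let $f\ge0$ be axisymmetric with $\int v_1^2f\,dv\le2J_1$, and let $K\ge2$, $R\ge1$. Then
\begin{align}
\rho(f\1_{B_R})\,m_4(f\1_{B_R})&\le C_R\Big(K+\frac{D_*(f)}{\log K}\Big),\label{low}\\
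\rho(f)\,m_4(f)&\le C_R\Big(K+\frac{D_*(f)}{\log K}\Big)+2\rho(f)\int_{|v|>R}|v|^4f\,dv .\label{rhom4}
\end{align}
If $\ga\ge0$, then also
\begin{align}\label{cold}
\iint_{|w|\le1}\Phi_n(|w|)|w|^2ff_*\,dv_*dv\le CK\rho(f)+\frac{CD_n(f)}{\log K}.
\end{align}
\end{Lem}
\begin{proof}
The set $\{\si:\pi/4\le\th\le\pi/2\}$ has measure $\sqrt2\pi$. The set of $\si$ for which $\min\{|v'_1|,|v'_{*1}|\}<|w|/32$ has measure at most $\pi/2$. Let $0\le\omega(r)\le\Phi_n(r)$. Multiply \eqref{DL} by $\omega(|w|)$ and integrate over the difference of these two sets, and then over $(v,v_*)$. After exchanging pre- and post-collisional variables, we find
\begin{align*}
\iint\omega\,ff_*\le CK\iint_{|v_1|,|v_{*1}|\ge|w|/32}\omega\,ff_*+\frac{CD_n(f)}{\log K}.
\end{align*}
When $\ga\ge0$ and $\omega=\Phi_n(r)r^2\1_{r\le1}$, we have $\omega\le Cv_1^2$ in the integral on the right. This gives \eqref{cold}. The same argument with $\omega=\Phi_*$ and $D_*$, using $\Phi_*\le|w|^4\le Cv_1^2v_{*1}^2$, gives
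\begin{align*}
\iint\Phi_*(|w|)ff_*\le C\Big(K+\frac{D_*(f)}{\log K}\Big).
\end{align*}
Let $g=f\1_{B_R}$. By axisymmetry its mean velocity $\bar v$ is parallel to $e_1$, so $\rho(g)|\bar v|^2\le2J_1$. Jensen's inequality gives
\begin{align*}
\rho(g)m_4(g)\le8\rho(g)\int|v-\bar v|^4g\,dv+8\rho(g)^2|\bar v|^4\le8\iint|w|^4gg_*+32J_1^2 .
\end{align*}
Since $|w|^4\le C_R\Phi_*(|w|)$ on $B_R\times B_R$, we obtain \eqref{low}. Finally, $\rho(f-g)m_4(g)\le\rho(f)m_4(f-g)$, and \eqref{rhom4} follows.
\end{proof}

\subsection{Compactness and rigidity}
Fix $\de_J>0$ so small that $J_0'>0$ and $J_0'J_2'>(J_1')^2$ whenever $|\J'-\J|\le\de_J$. For $\Lambda\ge1$, let $\F_\Lambda$ be the set of axisymmetric $f\ge0$ such that
\begin{align*}
\|f\|_8+D_*(f)\le\Lambda,\qquad\Big|\int v_1\psi f\,dv-\J\Big|\le\de_J .
\end{align*}

\begin{Lem}\label{LemRigid}
\begin{enumerate}
\item $\F_\Lambda$ is weakly relatively compact in $L^1$.
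\item There are $K_0,C_\Lambda$ such that $\int_{\{f>K_0\}}\<v\>^{-2}f\log f\,dv\le C_\Lambda D_*(f)$ for all $f\in\F_\Lambda$.
\item If $f_i\in\F_\Lambda$, $D_*(f_i)\to0$ and $\int v_1\psi f_i\,dv\to\J$, then a subsequence of $f_i$ converges in $L^1_4$ to $M_-$ or to $M_+$.
\end{enumerate}
\end{Lem}
\begin{proof}
Constants in this proof depend on $\Lambda$.

(1) The closure of $\F_\Lambda$ for the narrow convergence of measures is compact. Its elements are axisymmetric and satisfy the same flux constraint. None of them is concentrated at one point, because an axisymmetric point mass has $J_0'J_2'=(J_1')^2$. By compactness,
\begin{align}\label{nulow}
\nu_*(f)(v)\ge c\<v\>^{-2}\qquad\text{for }f\in\F_\Lambda .
\end{align}
Integrate \eqref{DL} against $B_*\,d\si dv_*$. We obtain a function $e\ge0$, with $\int e\,dv=4D_*(f)$, such that
\begin{align}\label{fQ}
f\le C_R\big(KQ_*^+(f)+e/\log K\big)\qquad\text{on }B_R .
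\end{align}
Set $g=\min\{f,C_RKQ_*^+(f)\}\1_{B_R}$. Then $\|f-g\|_0\le\Lambda R^{-8}+C'_R/\log K$, and $\N(g)\le C_{R,K}$ by Lemma \ref{LemGain}. The same lemma shows that $Q_*^+(g)$ is bounded. Now apply \eqref{fQ} with new parameters $R',K'$, and write
\begin{align*}
Q_*^+(f)=Q_*^+(g)+h,\qquad\|h\|_0\le C\|f-g\|_0 .
\end{align*}
Choose $R',K',R,K$ large, in this order. Then $f$ is dominated by the sum of a bounded function supported in $B_{R'}$ and a function of arbitrarily small $L^1$ norm, uniformly on $\F_\Lambda$. This proves (1).

(2) The flux constraint bounds $\rho(f)$ from below. By (1), there are $c,R>0$ such that, for every $v$, the set
\begin{align*}
A_v=\{v_*\in B_R:\ f(v_*)\ge c,\ |v-v_*|\ge c\}
\end{align*}
has measure at least $c$. Fix $v$ and $\si$. The maps $v_*\mapsto v'$ and $v_*\mapsto v'_*$ are injective on $\{\pi/4\le\th\le\pi/2\}$, with Jacobians $(1\mp\cos\th)/8$. Hence the pairs $(v_*,\si)$ in this angular range with $\max\{f',f'_*\}>L$ form a set of measure at most $C|\{f>L\}|\le C/L$.

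Fix $L$ large. There remains a set of pairs $(v_*,\si)$, of measure bounded below, on which $v_*\in A_v$, $f'f'_*\le L^2$ and $B_*\ge c\<v\>^{-2}$. If $f(v)>K_0$ and $K_0$ is large, then $E\ge cf(v)\log f(v)$ on this set. Integration in $v$ proves (2).

(3) By (1) we may assume $f_i\rightharpoonup f$ in $L^1$. The Cauchy--Schwarz inequality gives
\begin{align*}
\|Q_*(f_i)\|_0\le C\rho(f_i)D_*(f_i)^{1/2}\to0 .
\end{align*}
By Lemma \ref{LemGain}, $\nu_*(f_i)f_i$ converges strongly in $L^1$. Also $\nu_*(f_i)\to\nu_*(f)$ locally uniformly. By \eqref{nulow} and the moment bound, $f_i\to f$ in $L^1_4$. Fatou's lemma gives $f'f'_*=ff_*$ a.e.\ for $\th\le\pi/2$, and hence for all $\th$, on replacing $\si$ by $-\si$. A nonzero non-negative solution of this equation in $L^1_2$ is a Maxwellian \cite[Section 3.2]{CIP}. Since $f$ is axisymmetric with flux $\J$, Lemma \ref{LemRH} gives $f=M_\pm$.
\end{proof}

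\section{An anisotropic Povzner inequality}\label{SecPov}
Fix $k\ge7$; constants in this section may depend on $k$. For $t\ge0$ and a function $G$ on $\S^2$, set
\begin{align*}
\Psi_t(r)=r^k\Big(\frac{r^3}{r^3+t}\Big)^2,\qquad
\phi_t(v)=\Psi_t(|v|)\,G\Big(\frac v{|v|}\Big),\qquad
\Theta_t(v)=\Phi_n(|v|)\Psi_t(|v|).
\end{align*}
The parameter $t$ will be used to localize in space.

\begin{Prop}\label{PropPov}
Let $\rho_0>0$. There are a smooth axisymmetric function $G:\S^2\to(0,1]$ and constants $c,C,n_k$ with the following property. Let $n\ge n_k$ and $t\ge0$. Let $f\ge0$ be axisymmetric, with finite moments of all orders, $\rho(f)\ge\rho_0$ and $\int v_1^2f\,dv\le2J_1$. Then
\begin{align}\label{Pov}
\int Q_n(f)\phi_t\,dv\le-c\,\rho(f)\int\Theta_tf\,dv+C\,\frac{1+D_*(f)}{(1+t)^2}.
\end{align}
\end{Prop}

The proof uses scaling. Put $\hat\Psi_t=\Psi_t/\Psi_t(1)$ and $\hat\phi_t=\phi_t/\Psi_t(1)$, with $\hat\Psi_\infty(r)=r^{k+6}$. We regard $\hat\Psi_t$ also as a radial function of $v$. For $\lambda>0$ and $0\le r\le1$,
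\begin{align}\label{scale}
\phi_t(\lambda v)=\Psi_t(\lambda)\,\hat\phi_{t/\lambda^3}(v),\qquad r^{k+6}\le\hat\Psi_t(r)\le r^k .
\end{align}
If $G$ is smooth, then $t\mapsto\hat\phi_t$ is continuous from the compact interval $[0,\infty]$ into $C^2(B_2)$.

\subsection{The angular factor}
\begin{Lem}\label{LemG}
There are $c_0,C_0>0$ such that, for every $\de_0\in(0,\frac12)$, one can find a smooth axisymmetric $G:\S^2\to(0,1]$ with the following properties for all $t\in[0,\infty]$ and $|v|=1$.
\begin{enumerate}
\item[(a)] $\K_b\hat\phi_t(v,0)<0$.
\item[(b)] If $v_1=v_{*1}=0$ and $|v_*|\le1$, then $\K_b\hat\phi_t(v,v_*)\le C_0|w|^2$. If in addition $|w|\ge\de_0$, then $\K_b\hat\phi_t(v,v_*)\le-c_0$.
\end{enumerate}
\end{Lem}
\begin{proof}
Write $\hat v=v/|v|$. If $v=\omega\in\S^2$ and $v_*=0$, then $|v'|=\cos\frac\th2$ and $|v'_*|=\sin\frac\th2$. The directions $\hat v'$ and $\hat v'_*$ make angles $\frac\th2$ and $\frac{\pi-\th}2$ with $\omega$. By \eqref{scale}, for $G\ge0$,
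\begin{align*}
\K_b\hat\phi_t(\omega,0)\le\L G(\omega):=\int b\,\Big(\cos^k\tfrac\th2\,G(\hat v')+\sin^k\tfrac\th2\,G(\hat v'_*)-G(\omega)\Big)\,d\si .
\end{align*}
We can write
\begin{align*}
\L G(\omega)=\int\big(G(\omega')-G(\omega)\big)\,\mathsf j(\omega,d\omega')-\lambda_0G(\omega),\qquad
\lambda_0=\int b\,\big(1-\cos^k\tfrac\th2-\sin^k\tfrac\th2\big)\,d\si .
\end{align*}
Here $0<\lambda_0<\infty$, and $\mathsf j\ge0$ is a rotation-invariant, hence symmetric, jump kernel with $\int|\omega-\omega'|^2\,\mathsf j<\infty$. For (a) it suffices to have $\L G<0$.

We shall take $G\le1$, with $G=1$ on the equator $\{\omega_1=0\}$. For the pairs in (b) we then have
\begin{align}\label{planar}
\K_b\hat\phi_t=\K_b\hat\Psi_t-\int b\,\Big(\hat\Psi_t(|v'|)\big(1-G(\hat v')\big)+\hat\Psi_t(|v'_*|)\big(1-G(\hat v'_*)\big)\Big)\,d\si .
\end{align}
By \eqref{Kbound}, the first bound in (b) holds with $C_0$ independent of $G$. It remains to choose $G$.

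\smallskip\noindent{\bf Case 1: $\int b\,\th\,d\si=\infty$.}
Let $h_\de(s)=\sqrt{s^2+\de^2}-\de$ and $G(\omega)=1-\ve h_\de(\omega_1)$. The function $h_\de$ is convex and $1$-Lipschitz. The mean of $\omega'$ over the circle at angle $\vartheta$ from $\omega$ is $\omega\cos\vartheta$. Jensen's inequality gives
\begin{align*}
\L G\le\ve\int(1-\omega\cdot\omega')\,\mathsf j(\omega,d\omega')-\lambda_0(1-\ve)<0
\end{align*}
for a small $\ve>0$ independent of $\de$.

Consider a pair as in (b) with $|w|\ge\de_0$. For $\th\le\frac12$ we have $\frac12\le|v'|\le\frac32$. Also $v'_1=\frac12|w|\sin\th\cos\chi$, where $\chi$ is the azimuth of $\si$ measured from $e_1$. The integral in \eqref{planar} is therefore at least
\begin{align*}
2^{-k-6}\ve\int_{\th\le1/2}b\,h_\de\big(\tfrac13\de_0\sin\th\cos\chi\big)\,d\si .
\end{align*}
By monotone convergence, this tends to $+\infty$ as $\de\to0$. So (b) holds with $c_0=1$ if $\de$ is small.

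\smallskip\noindent{\bf Case 2: $\int b\,\th\,d\si<\infty$.}
Now $\int|\omega-\omega'|\,\mathsf j<\infty$. Let $A_\de=\{|\omega_1|\le\de\}$. Among functions of finite energy with $g\ge1$ on $A_\de$, let $g$ minimize the Dirichlet form of $-\L$,
\begin{align*}
\mathcal E(g,g)=\frac12\iint\big(g(\omega')-g(\omega)\big)^2\,\mathsf j(\omega,d\omega')\,d\omega+\lambda_0\int g^2\,d\omega .
\end{align*}
The minimizer is unique, and hence axisymmetric. By truncation, $0\le g\le1$. It satisfies $\mathcal E(g,h)\ge0$ for every smooth $h\ge0$. Moreover,
\begin{align*}
\lambda_0\|g\|_{L^2}^2\le\mathcal E(\1_{A_\de},\1_{A_\de})\le C\int\min\{\de,|\omega-\omega'|\}\,\mathsf j+C\de\to0\qquad\text{as }\de\to0 .
\end{align*}
Let $\tilde g$ be the convolution of $g$ with a smooth rotation-invariant probability kernel of radius less than $\de$. Since $\L$ commutes with this convolution, $\L\tilde g\le0$. Also $\tilde g=1$ on the equator. Set $G=\de+(1-\de)\tilde g$. Then $\L G\le-\lambda_0\de<0$, and $\|G\|_{L^1(\S^2)}\to0$ as $\de\to0$.

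We claim that, for $|v|,|v_*|\le1$ and $|w|\ge\de_0$,
\begin{align}\label{proj}
\int_{\S^2}\big(G(\hat v')+G(\hat v'_*)\big)\,d\si\le C_{\de_0}\|G\|_{L^1(\S^2)}^{1/2}.
\end{align}
Write $v'=V+r\si$ with $r=|w|/2$. The map $\si\mapsto\hat v'$ is at most two-to-one, with Jacobian $r^2|\si\cdot v'|/|v'|^3$. So the region $|\si\cdot v'|\ge\ve$ contributes at most $C_{\de_0}\|G\|_{L^1}/\ve$. Its complement $\{|\si\cdot V+r|<\ve\}$ has measure at most $C\ve/r$. Optimizing in $\ve$, and using $\si\mapsto-\si$ for $v'_*$, we get \eqref{proj}.

Put $c_0=\frac13\int_{\th\ge\pi/4}b\,d\si$, and consider a pair as in (b) with $|w|\ge\de_0$. By \eqref{planar} and \eqref{Kbound}, we can fix $\th_0\le\pi/4$, independently of $G$, so that the angles $\th<\th_0$ contribute at most $c_0$ to $\K_b\hat\phi_t$. Since $\hat\phi_t(v)=1$, the other angles contribute at most
\begin{align*}
-3c_0+C_{\th_0}\int\big(G(\hat v')+G(\hat v'_*)\big)\,d\si .
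\end{align*}
By \eqref{proj}, this is at most $-2c_0$ when $\de$ is small. This proves (b).
\end{proof}

\subsection{Proof of Proposition \ref{PropPov}}
Let $O_\chi$ be the rotation of angle $\chi$ about $e_1$, and set
\begin{align*}
\bar K(v,v_*)=\frac1{2\pi}\int_0^{2\pi}\Phi_n(|v-O_\chi v_*|)\,\K_{b_n}\phi_t(v,O_\chi v_*)\,d\chi .
\end{align*}
This function is symmetric in $(v,v_*)$, and $\int Q_n(f)\phi_t\,dv=\frac12\iint\bar Kff_*$ for axisymmetric $f$.

\smallskip\noindent{\bf Step 1. A single pair.}
We show that $G$ and $\de_1>0$ can be chosen so that, for large $n$, all $t\ge0$ and $|v_*|\le|v|$,
\begin{align}\label{pair}
\begin{aligned}
&|\bar K|\le C\Theta_t(v),\\
&\bar K\le-c\Theta_t(v)\quad\text{if }|v_*|\le\de_1|v|\ \text{ or }\ |v_1|+|v_{*1}|\le\de_1|v| .
\end{aligned}
\end{align}
Let $\beta=2+\min\{\ga,0\}\in(0,2]$. By \eqref{scale}, $\bar K/\Theta_t(v)$ is an azimuthal mean of $\Xi(|w|)\tilde K_n$, evaluated at the pair rescaled to $|v|=1$. Here
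\begin{align*}
\tilde K_n=|w|^{\beta-2}\K_{b_n}\hat\phi_{t/\lambda^3},\qquad\Xi(r)=r^{2-\beta}\,\frac{\Phi_n(\lambda r)}{\Phi_n(\lambda)},
\end{align*}
and $\lambda$ is the original value of $|v|$. We have $\Xi(1)=1$ and $0\le r\Xi'/\Xi\le6$. Hence $\Xi\le2^6$ on $[0,2]$ and $\Xi\ge2^{-6}$ on $[\frac12,2]$.

By \eqref{Kbound}, $\tilde K_n$ converges uniformly to the continuous function $\tilde K=|w|^{\beta-2}\K_b\hat\phi$ on the compact set where $|v|=1$, $|v_*|\le1$ and the parameter of $\hat\phi$ lies in $[0,\infty]$. This gives the first line of \eqref{pair}. Together with Lemma \ref{LemG}(a), it also gives the second line when $|v_*|\le\de_1|v|$.

Take the function $G$ of Lemma \ref{LemG} corresponding to a $\de_0$ with $C_0\de_0^\beta\le2^{-18}c_0$. On pairs with $v_1=v_{*1}=0$ we have $\tilde K\le2^{-18}c_0$, and $\tilde K\le-c_0/4$ if $|w|\ge\frac12$. Hence, if $|v_1|+|v_{*1}|\le\de_1$ with $\de_1$ small, and $n$ is large,
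\begin{align*}
\tilde K_n\le2^{-17}c_0,\qquad\text{and}\qquad\tilde K_n\le-c_0/8\ \text{ if }|w|\ge\tfrac12 .
\end{align*}
For at least half of the angles $\chi$ we have $v_\perp\cdot(O_\chi v_*)_\perp\le0$, and then $|v-O_\chi v_*|\ge|v_\perp|\ge\frac12$. So the mean is at most $-2^{-10}c_0+2^{-11}c_0<0$. This proves \eqref{pair}.

\smallskip\noindent{\bf Step 2. Integration.}
The function $\Theta_t$ is increasing in $|v|$, with logarithmic derivative at most $k+10$. Let $R\ge1$ and $|v|\ge\max\{R,|v_*|\}$. If neither condition in \eqref{pair} holds, then $\Theta_t(v)\approx\Theta_t(v_*)$, and one of $|v_1|,|v_{*1}|$ exceeds $\de_1R/2$. Writing $\Theta=\Theta_t(v)$ and $\Theta_*=\Theta_t(v_*)$, we therefore have for all pairs
\begin{align*}
\bar K\le-c(\Theta+\Theta_*)+C\Theta\1_{|v_{*1}|\ge\de_1R/2}+C\Theta_*\1_{|v_1|\ge\de_1R/2}+C(\Theta+\Theta_*)\1_{|v|,|v_*|\le R},
\end{align*}
with constants independent of $R$. The mass of $f$ in $\{|v_1|\ge\de_1R/2\}$ is at most $8J_1/(\de_1R)^2$, while $\rho(f)\ge\rho_0$. So for a fixed large $R$, the second and third terms are absorbed by the first after integration against $ff_*$. On $B_R$ we have $\Theta_t\le C_R(1+t)^{-2}|v|^4$, and the last term is estimated by \eqref{low} with $K=2$. This proves \eqref{Pov}.\qed

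\section{The inflow problem in a slab}\label{SecSlab}
We move the transport speed away from zero and define
\begin{gather*}
a_n(v)=v_1+n^{-4}\operatorname{sgn}v_1,\qquad\J^n=\int a_n\psi M_-\,dv,\qquad
\kappa(f)=\min\{1,n^{16}\|f\|_3^{-2}\},\\
\H_n[f]=\int a_n\Big(f\log\frac f{M_-}-f+M_-\Big)\,dv .
\end{gather*}
The factor $\kappa$ only changes the space variable, and we show in Section \ref{SecUnif} that it equals one. For $\al\in\R^3$, let $M^\al=M_-e^{\al\cdot\psi}$. By Lemma \ref{LemRH}(3), we can fix $r_0,c_1>0$ so that, for $|\al|\le r_0$ and large $n$, we have $M^\al\le Ce^{-c|v|^2}$ and
\begin{align}\label{convex}
\mathcal P_n(\al):=\int a_nM_-\big(e^{\al\cdot\psi}-1-\al\cdot\psi\big)\,dv\ge c_1|\al|^2 .
\end{align}
Since $\J^n\to\J$, we may also assume $J_1^n\le2J_1$. Finally, fix $\eta$ and $\bar\tau>1$ with
\begin{align*}
0<\eta<\min\{c_1r_0^2,\Delta\},\qquad\bar\tau\int_{v_1<0}v_1^2M_-\,dv>2J_1 .
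\end{align*}

\begin{Prop}\label{PropSlab}
For every large $n$ there are $|\al|<r_0$, $\tau\in[1,\bar\tau)$ and an axisymmetric function $0<F\le n^{39}$ which solves
\begin{align}\label{slab}
\left\{\begin{aligned}
&a_n\pa_xF=\kappa(F)Q_n(F)&&\text{in }[-n,n]\times\R^3,\\
&F(-n,v)=M^\al(v)&&\text{for }v_1>0,\\
&F(n,v)=\tau M_-(v)&&\text{for }v_1<0 .
\end{aligned}\right.
\end{align}
The function $F$ is Lipschitz in $x$ with values in every $L^1_k$, and
\begin{gather}
\int a_n\psi F\,dv\equiv\J^n,\qquad\H_n[F(0)]=-\eta,\label{phase}\\
\frac d{dx}\H_n[F]=-\kappa(F)D_n(F),\qquad\int_{-n}^n\kappa(F)D_n(F)\,dx\le C .\label{Hthm}
\end{gather}
\end{Prop}
\begin{proof}
{\bf Step 1. The map.}
Let $F\in C([-n,n];L^1_3)$ be non-negative and axisymmetric, and let $|\al|\le r_0$ and $\tau\in[1,\bar\tau]$. Let $H$ be the solution of the linear equation
\begin{align*}
a_n\pa_xH+\kappa(F)\nu_n(F)H=\kappa(F)Q_n^+(F)
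\end{align*}
with the inflow data of \eqref{slab}. For $v_1>0$,
\begin{align}\label{Duh}
H(x)=e^{-A(-n,x)}M^\al+\int_{-n}^xe^{-A(x',x)}\,\frac{\kappa Q_n^+(F)(x')}{a_n}\,dx',\qquad
A(x',x)=\int_{x'}^x\frac{\kappa\nu_n(F)}{a_n},
\end{align}
and there is a similar formula for $v_1<0$. Define
\begin{align*}
\tilde\al=\mathrm{Pr}\Big(\al+\J^n-\int a_n\psi H(-n)\,dv\Big),\qquad
\tilde\tau=\mathrm{Pr}\big(\tau+\eta+\H_n[H(0)]\big),
\end{align*}
where $\mathrm{Pr}$ is the nearest-point projection onto $\{|\al|\le r_0\}$ and onto $[1,\bar\tau]$, respectively. We look for a fixed point of $(F,\al,\tau)\mapsto(H,\tilde\al,\tilde\tau)$.

\smallskip\noindent{\bf Step 2. Schauder's theorem.}
Since $v_1'$ is an affine function of $\si_1$ with slope $|w|/2$,
\begin{align*}
\int_{\S^2}\frac{d\si}{|a_n(v')|}\le C_n\<w\>^{-1/2}.
\end{align*}
For $k\ge1$ we have $\<v'\>^k\<w\>^{-1/2}\le C_k\<v\>^{k-1/2}\<v_*\>^{k-1/2}$. Hence
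\begin{align}\label{half}
\|Q_n^+(f)/a_n\|_k\le C_{n,k}\|f\|_{k-1/2}^2 .
\end{align}
We have $|a_n|\ge n^{-4}$, $\kappa\|F\|_3^2\le n^{16}$ and $\kappa\|F\|_3\le n^8$. So \eqref{Duh}, \eqref{half} and Lemma \ref{LemGain} give
\begin{align*}
\|H(x)\|_{7/2}\le R_1,\qquad\N(H(x))\le R_2:=Cn^{23},\qquad\|H\|_{L^\infty}\le C+Cn^{15}\sup_x\N(F(x)),
\end{align*}
where $R_1$ depends on $n$ but not on $F$. Let $\mathcal C$ be the closed convex set of functions $F$ as in Step 1 such that $\|F(x)\|_{7/2}\le R_1$, $\N(F(x))\le R_2$ and $F\le n^{39}$. For large $n$, $F\in\mathcal C$ implies $H\in\mathcal C$.

The image of $\mathcal C$ is relatively compact. Indeed, the equation bounds $\pa_xH$ in $L^1_3$. By Lemma \ref{LemGain}(2), the functions $\kappa Q_n^+(F(x))$ stay in a compact subset of $L^1$. The factors $e^{-A}$ and $e^{-A}/a_n$ are uniformly bounded and Lipschitz in $v$ on each half-space. By \eqref{Duh}, and because the closed convex hull of a compact set is compact, $H(x)$ stays in a compact subset of $L^1$. The bound in $L^1_{7/2}$ makes this set compact in $L^1_3$, and the Arzel\`a--Ascoli theorem applies.

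Continuity of $(F,\al,\tau)\mapsto H$ follows from \eqref{Duh}. For $0\le f\le K$,
\begin{align}\label{flog}
|f\log f|\le C_K\big(\<v\>f+e^{-\<v\>/2}\big),
\end{align}
so $\H_n$ is continuous in $L^1_3$ on uniformly bounded sets. Schauder's theorem now gives a fixed point $(F,\al,\tau)$, and $F$ solves \eqref{slab}.

By \eqref{Duh} and \eqref{half}, all moments of $F$ are bounded in $x$. By \eqref{Duh}, $F$ is bounded below by a positive multiple of its inflow data, so $|\log F|\le C_n\<v\>^2$. We may therefore test the equation with $\psi$ and with $\log(F/M_-)$. It follows that $\J^F=\int a_n\psi F\,dv$ is constant and that $\frac d{dx}\H_n[F]=-\kappa D_n(F)\le0$.

\smallskip\noindent{\bf Step 3. The projections are inactive.}
The identities $\tilde\al=\al$ and $\tilde\tau=\tau$ mean the following.
\begin{itemize}
\item $\J^n-\J^F=\mu\al$ for some $\mu\ge0$, and $\mu=0$ if $|\al|<r_0$.
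\item If $\H_n[F(0)]<-\eta$, then $\tau=1$. If $\H_n[F(0)]>-\eta$, then $\tau=\bar\tau$.
\end{itemize}
Suppose $\tau=1$. At $x=n$, the integrand of $\H_n$ then vanishes for $v_1<0$ and is non-negative for $v_1>0$. Thus $\H_n[F(0)]\ge\H_n[F(n)]\ge0$. So the case $\H_n[F(0)]<-\eta$ cannot occur.

In the same way, the entropy flux relative to $M^\al$ is non-positive at $x=-n$:
\begin{align*}
0\ge\int a_n\Big(F\log\frac F{M^\al}-F+M^\al\Big)\,dv=\H_n[F(-n)]+\al\cdot(\J^n-\J^F)+\mathcal P_n(\al).
\end{align*}
With \eqref{convex}, this gives
\begin{align*}
(\mu+c_1)|\al|^2\le-\H_n[F(-n)]\le-\H_n[F(0)]\le\eta<c_1r_0^2 .
\end{align*}
Hence $|\al|<r_0$ and $\J^F=\J^n$. Next, $a_nv_1\ge v_1^2$, so
\begin{align*}
\tau\int_{v_1<0}v_1^2M_-\,dv\le\int a_nv_1F(n)\,dv=J_1^n\le2J_1 .
\end{align*}
Thus $\tau<\bar\tau$, and $\H_n[F(0)]=-\eta$. Finally, dropping the outgoing velocities gives $\H_n[F(-n)]\le C$ and $\H_n[F(n)]\ge-C$. This completes the proof of \eqref{Hthm}.
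\end{proof}

\section{Uniform estimates}\label{SecUnif}
Let $F_n$ be the solution given by Proposition \ref{PropSlab}.

\begin{Prop}\label{PropUnif}
For large $n$ we have $\kappa(F_n)\equiv1$. For each $k\ge0$, and $n$ large depending on $k$, set
\begin{align*}
Y_{n,k}(x)=\|F_n(x)\|_k+\rho(F_n(x))\,m_4(F_n(x)).
\end{align*}
There is a modulus $\varpi_k$, bounded on $[0,1]$ and with $\varpi_k(0^+)=0$, such that
\begin{align}\label{UI}
\int_AY_{n,k}\,dx\le\varpi_k(|A|)
\end{align}
for every measurable $A\subset[-n,n]$ of diameter at most one.
\end{Prop}
\begin{proof}
Use the variable $y=\int_0^x\kappa(F_n)\,dx'$, and write $F$ for $F_n$ in this variable. Then $a_n\pa_yF=Q_n(F)$ on an interval $I$ of length at most $2n$, and $\int_ID_n(F)\,dy\le C$. By \eqref{phase},
\begin{align*}
\int v_1^2F\,dv\le2J_1,\qquad J_0^n\le\sqrt{2J_1\rho(F)}+\rho(F).
\end{align*}
In particular $\rho(F)\ge\rho_0>0$, with $\rho_0$ independent of $n$.

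\smallskip\noindent{\bf Step 1. Local moments.}
Fix $k\ge7$ and $y_0\in I$. Test the equation with $\phi_t$, where $t=\de|y-y_0|$ and $\de\in(0,1]$ is to be chosen. The outgoing boundary terms have a favourable sign, and the incoming ones are bounded. Proposition \ref{PropPov} gives
\begin{align*}
c\int_I\rho(F)\int\Theta_tF\,dvdy\le C+\de\int_I\int|a_n\pa_t\Psi_t|\,F\,dvdy+C\int_I\frac{1+D_n(F)}{(1+t)^2}\,dy .
\end{align*}
We have $|\pa_t\Psi_t|=2\Psi_t/(|v|^3+t)$. For $|v|\ge1$, this and $\Phi_n(|v|)\ge|v|^{-2}$ give $|a_n\pa_t\Psi_t|\le C\Theta_t$. This part is absorbed by the left-hand side if $\de$ is small, independently of $n$ and $y_0$. For $|v|\le1$ we have $|a_n\pa_t\Psi_t|\le C(1+t)^{-2}|v|^4$, and by \eqref{low},
\begin{align*}
m_4(F\1_{B_1})^2\le\rho(F\1_{B_1})\,m_4(F\1_{B_1})\le C(1+D_n(F)).
\end{align*}
So the remaining terms are bounded by a constant $C_k$. For $|y-y_0|\le1$ and $|v|\ge1$ we have $\Theta_t\ge\frac14|v|^{k-2}$. Combining this with \eqref{rhom4} for $R=1$, and recalling that $k$ is arbitrary, we obtain for every $k\ge4$
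\begin{align}\label{moments}
\int_{I\cap[y_0-1,y_0+1]}\rho(F)\,m_k(F)\,dy\le C_k .
\end{align}

\smallskip\noindent{\bf Step 2. Removal of $\kappa$.}
We have $\int b_n\,d\si\le Cn$ and $\Phi_n\le n\min\{1,|w|^4\}$. Hence $\|Q_n^+(F)\|_3\le Cn^2\rho(F)m_4(F)$. Integrate the equation from the left end of $I$ for $v_1>0$, and from the right end for $v_1<0$. By \eqref{moments},
\begin{align*}
\int|a_n|\<v\>^3F(y)\,dv\le C+Cn^2\int_I\rho(F)m_4(F)\,dy\le Cn^3 .
\end{align*}
Thus $\|F(y)\|_3\le Cn^7<n^8$ for large $n$. This means that $\kappa\equiv1$ and $y=x$.

\smallskip\noindent{\bf Step 3. The density.}
By the Cauchy--Schwarz inequality and $\rho(F)\le Cn^7$, the energy flux satisfies
\begin{align*}
J_2^n\le\int|v_1||v|^2F\,dv+n^{-4}m_2(F)\le\Big(\sqrt{2J_1}+n^{-4}\sqrt{\rho(F)}\Big)\sqrt{m_4(F)}\le C\sqrt{m_4(F)} .
\end{align*}
Since $J_2^n\to J_2>0$, we get $m_4(F)\ge c$, and so $\rho(F)\le C\rho(F)m_4(F)$.

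Let $A$ be as in the statement. By \eqref{rhom4} and \eqref{moments} with $k=8$,
\begin{align*}
\int_A\rho(F)m_4(F)\,dx\le C_R\Big(K|A|+\frac1{\log K}\Big)+CR^{-4}.
\end{align*}
This is as small as we wish if we take $R$ large, then $K$ large, then $|A|$ small. Finally, $\|F\|_k\le C_R\rho(F)+C_kR^{-1}m_{k+4}(F)$ for $R\ge1$, and $m_{k+4}$ is controlled by \eqref{moments} because $\rho(F)\ge\rho_0$. This proves \eqref{UI}.
\end{proof}

\section{Construction of the profile}\label{SecLimit}
\subsection{The two halves of the slab}
\begin{Lem}\label{LemHalves}
Let $z_n\in[-n,n]$ be such that $\|F_n(z_n)\|_8$ is bounded and $D_n(F_n(z_n))\le n^{-1/2}$.
\begin{enumerate}
\item If $z_n\le0$, then $F_n(z_n)\to M_-$ in $L^1_4$ and $\H_n[F_n(z_n)]\to0$.
\item If $z_n\ge0$, then $F_n(z_n)\to M_+$ in $L^1_4$ and $\H_n[F_n(z_n)]\to-\Delta$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $f_n=F_n(z_n)$. By \eqref{phase}, $\int v_1\psi f_n\,dv\to\J$. By Lemma \ref{LemRigid}(3), every subsequence has a further subsequence that converges in $L^1_4$, and almost everywhere, to some $M\in\{M_-,M_+\}$.

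We claim that the entropy flux converges along this subsequence. Take $K_0$ as in Lemma \ref{LemRigid}(2), and larger than $1+\sup M_\pm$. Splitting at $|v|=\log n$ and using $f_n\le n^{39}$, we get
\begin{align*}
\int_{\{f_n>K_0\}}|a_n|f_n\log f_n\,dv\le C(\log n)^3D_*(f_n)+C\log n\int_{|v|>\log n}\<v\>f_n\,dv\to0 .
\end{align*}
On $\{f_n\le K_0\}$ we use \eqref{flog} and Vitali's theorem. By Lemma \ref{LemRH}(2), $\H_n[f_n]$ therefore tends to $0$ if $M=M_-$, and to $-\Delta$ if $M=M_+$.

By \eqref{phase} and \eqref{Hthm}, $\H_n[f_n]\ge-\eta$ if $z_n\le0$, and $\H_n[f_n]\le-\eta$ if $z_n\ge0$. Since $0<\eta<\Delta$, this determines $M$.
\end{proof}

By \eqref{Hthm} and \eqref{UI},
\begin{align}\label{bad}
\big|\{x\in[-n,n]:\ \|F_n(x)\|_8>\Lambda\ \text{ or }\ D_n(F_n(x))>n^{-1/2}\}\big|\le Cn/\Lambda+Cn^{1/2}.
\end{align}
Hence $F_n(n\xi)\to M_\pm$ in $L^1_4$, in measure with respect to $\xi\in\pm(0,1)$. We can also choose points as in Lemma \ref{LemHalves} in $[-n,-n/2]$ and in $[n/2,n]$. Integrating \eqref{Hthm} between them gives
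\begin{align}\label{sharp}
\limsup_{n\to\infty}\int_{-n/2}^{n/2}D_n(F_n)\,dx\le\Delta .
\end{align}

\subsection{Centering}
The Maxwellians $M_\pm$ are distinct and have the same value of $\int v_1^2M_\pm\,dv$. So we can choose $\chi_0\in C_c^\infty(\{v_1\ne0\})$ with $0\le\chi_0\le v_1^2$ and
\begin{align*}
\lambda_-:=\int\chi_0M_-\,dv<\lambda_+:=\int\chi_0M_+\,dv .
\end{align*}
Put $\bar\lambda=(\lambda_-+\lambda_+)/2$ and $\lambda_n(x)=\int\chi_0F_n(x)\,dv\in[0,2J_1]$. By the convergence in measure just proved,
\begin{align*}
\frac1n\int_0^{n\xi}(\lambda_n-\bar\lambda)\,dx\to\frac{\lambda_+-\lambda_-}2\,|\xi|\qquad\text{uniformly for }|\xi|\le1 .
\end{align*}
Let $x_n$ be a minimum point of $x\mapsto\int_0^x(\lambda_n-\bar\lambda)$ on $[-n,n]$. Then $x_n=o(n)$. From now on $F_n$ and $\lambda_n$ denote the translates by $x_n$. They are defined on intervals that exhaust $\R$. By minimality, for each $\ell>0$ and all large $n$,
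\begin{align}\label{sun}
\int_{-\ell}^0(\lambda_n-\bar\lambda)\,dx\le0\le\int_0^\ell(\lambda_n-\bar\lambda)\,dx .
\end{align}

\subsection{Proof of Theorem \ref{Main}}
{\bf Step 1. Compactness.}
Let $A\subset\R$ be a bounded interval. Outside a subset of $A$ of measure $C_A/\Lambda$, we have $F_n(x)\in\F_\Lambda$ for large $n$. By \eqref{UI} and Lemma \ref{LemRigid}(1), the sequence $\<v\>^kF_n$ is uniformly integrable and tight on $A\times\R^3$, for each $k$. Along a subsequence,
\begin{align*}
\<v\>^kF_n\rightharpoonup\<v\>^kF\quad\text{weakly in }L^1(A\times\R^3),\quad\text{for all }A\text{ and }k ,
\end{align*}
where $F\ge0$ is axisymmetric.

Let $\phi\in C_c^2(\R^3)$ vanish on $B_\de$. Then $\K_{b_n}\phi=0$ when $|v|^2+|v_*|^2\le\de^2$. Since $0<2+\ga\le4$, \eqref{Kbound} gives
\begin{align}\label{dom}
\Phi_n(|w|)\,|\K_{b_n}\phi|\le C_\de\|\phi\|_{C^2}\big(|v|^4+|v_*|^4\big).
\end{align}
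For $\chi\in C_c^\infty(\{v_1\ne0\})$, take $\phi=\chi/a_n$, which is bounded in $C^2$. We obtain
\begin{align*}
\Big|\frac d{dx}\int\chi F_n\,dv\Big|\le C_\chi\,\rho(F_n)m_4(F_n).
\end{align*}
By \eqref{UI}, the functions $\int\chi F_n\,dv$ have a common modulus of continuity. They converge locally uniformly to $\int\chi F\,dv$, which is thus uniformly continuous on $\R$.

By uniform integrability, $\int\chi F_n\,dv\to\int\chi F\,dv$ in $L^1_{loc}(\R)$ for every continuous $\chi$ of polynomial growth. After a diagonal extraction, we have for a.e.\ $x$
\begin{align}\label{narrow}
F_n(x)\to F(x)\quad\text{narrowly, with convergence of all moments}.
\end{align}

\smallskip\noindent{\bf Step 2. Proof of (1).}
By \eqref{narrow} and Fatou's lemma, $F$ satisfies \eqref{UI}. By \eqref{phase}, it has flux $\J$ for a.e.\ $x$.

Fix $x$ such that \eqref{narrow} holds and $\liminf D_n(F_n(x))<\infty$. Along a subsequence realizing this lower limit, $F_n(x)$ lies in some $\F_\Lambda$, so it converges weakly in $L^1$. Then $F_nF_{n*}$ and $F_n'F_{n*}'$ converge weakly as well. Since $E$ is jointly convex in these two products,
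\begin{align*}
D_j(F(x))\le\liminf_{n\to\infty}D_n(F_n(x))\qquad\text{for each }j .
\end{align*}
Let $j\to\infty$, and use Fatou's lemma, \eqref{sharp} and $x_n=o(n)$. This gives $\int_\R D(F)\,dx\le\Delta$.

\smallskip\noindent{\bf Step 3. Proof of (2).}
For large $n$,
\begin{align*}
-\iint a_nF_n\,\pa_x\varphi\,dvdx=\frac12\int\Big(\iint\Phi_n(|w|)\,\K_{b_n}\varphi\,F_nF_{n*}\,dv_*dv\Big)\,dx .
\end{align*}
The left-hand side converges by Step 1. By \eqref{Kbound}, \eqref{Kconv} and \eqref{narrow}, the inner integral on the right converges for a.e.\ $x$. It remains to check that it is uniformly integrable in $x$.

If $\varphi$ vanishes near $\{v=0\}$, this follows from \eqref{dom} and \eqref{UI}. If $\ga\ge0$ and $\varphi$ is arbitrary, then \eqref{Kbound} and \eqref{cold} give, for every $K\ge2$,
\begin{align*}
\iint\Phi_n(|w|)\,|\K_{b_n}\varphi|\,F_nF_{n*}\le C\rho(F_n)m_4(F_n)+CK\rho(F_n)+\frac{CD_n(F_n)}{\log K}.
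\end{align*}
This is uniformly integrable by \eqref{UI} and \eqref{Hthm}. Vitali's theorem proves \eqref{weak}, and the same bounds give absolute convergence.

\smallskip\noindent{\bf Step 4. Proof of (3).}
As $|y|\to\infty$, we have $\int_y^{y+1}D(F)\,dx\to0$, while $\int_y^{y+1}\|F\|_8\,dx$ stays bounded. By Lemma \ref{LemRigid}(3),
\begin{align}\label{dist}
\min_\pm\|F(y+\cdot)-M_\pm\|_4\to0\qquad\text{in measure on }[0,1].
\end{align}
The function $\lambda(x)=\int\chi_0F(x)\,dv$ is uniformly continuous. So \eqref{dist} shows that its distance to $\{\lambda_-,\lambda_+\}$ tends to zero as $|x|\to\infty$. By continuity, $\lambda$ converges to one of these two values at each end of the line.

The inequalities \eqref{sun} pass to the limit and hold for $\lambda$, for every $\ell>0$. They force $\lambda(-\infty)=\lambda_-$ and $\lambda(+\infty)=\lambda_+$. Hence, by \eqref{dist}, $\|F(y+\cdot)-M_\pm\|_0\to0$ in measure as $y\to\pm\infty$. The uniform integrability \eqref{UI} gives \eqref{ends} for $k=0$, and interpolation gives it for all $k$.

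\smallskip\noindent{\bf Step 5. Proof of (4).}
Let $b$ be integrable and $\ga\ge0$. For each $\de>0$, the integrals of the gain and loss terms over $\{|v|\ge\de\}$ are bounded by $C_\de\,\rho(F)m_4(F)$. So \eqref{weak} says that $v_1\pa_xF=Q(F)$ in $L^1_{loc}(\R\times(\R^3\setminus\{0\}))$. This gives the absolute continuity in $x$.

By \eqref{UI}, the map $x\mapsto v_1F(x)\1_{|v|\ge\de}$ is uniformly continuous with values in $L^1$. Together with \eqref{ends}, this shows that $v_1^2F(x)\to v_1^2M_\pm$ in $L^1_{loc}(\R^3\setminus\{0\})$ as $x\to\pm\infty$. By Fatou's lemma, $\int v_1^2F(x)\,dv\le J_1=\int v_1^2M_\pm\,dv$ for every $x$. Scheff\'e's lemma now gives convergence in $L^1(\R^3)$. This completes the proof of Theorem \ref{Main}.\qed

\end{document}
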